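\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\title[Minimal aperiodic subshifts of finite type]{Minimal aperiodic subshifts of finite type on polycyclic and arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

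\begin{document}

\begin{abstract}
We construct subshifts of finite type that are strongly aperiodic, minimal and uniquely ergodic on every virtually polycyclic group that is not virtually cyclic, and on every irreducible non-uniform lattice in a linear semisimple Lie group of higher rank. The local rules force each site to display the two leading $p$-adic digits of a matrix. They leave room for one line defect or one point defect, and all of these defects are limits of configurations without defects.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{Sec:Intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Two groups guide this work: the discrete Heisenberg group and $\SL_N(\Z)$ with $N\geq 3$. On each of them we look for finitely many local rules such that no solution has a period and any two solutions contain the same finite patches. Such rules are the symbolic version of perfect matching rules for a quasicrystal. On $\Z^2$, rules that exclude periods go back to Berger \cite{Ber66} and Robinson \cite{Rob71}, and rules with both properties are known as well, see e.g.\ \cite{Lab19,DR21}.

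On other groups, the first requirement has been met far more often than the second. One can always discard solutions until the remaining ones contain the same patches, but this may cost infinitely many additional rules. We give a finite set of rules that meets both requirements and also determines a unique invariant measure. The same rules work for the two guiding examples, and more generally for polycyclic groups and for non-uniform lattices of higher rank.

Let $\Gamma$ be a finitely generated group with neutral element $1$, and let $\Aa$ be a finite alphabet. The group acts on the compact space $\Aa^\Gamma$ of configurations by
\[
(g\omega)(\gamma):=\omega(g^{-1}\gamma),\qquad g,\gamma\in\Gamma .
\]
By a \emph{subshift} we mean a non-empty compact invariant set $\Omega\subseteq\Aa^\Gamma$. It is a \emph{subshift of finite type} (SFT) if there are a finite set $T\subseteq\Gamma$ and a set $L\subseteq\Aa^T$ of allowed patches with
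\[
\Omega=\bigl\{\omega\in\Aa^\Gamma \;\big|\; (\omega(\gamma t))_{t\in T}\in L \text{ for all }\gamma\in\Gamma\bigr\}.
\]
A subshift is \emph{strongly aperiodic} if $\Gamma$ acts freely on it, \emph{minimal} if it contains no smaller subshift, and \emph{uniquely ergodic} if it carries exactly one invariant Borel probability measure. It is \emph{strictly ergodic} if it is minimal and uniquely ergodic. A configuration $\omega$ is \emph{Toeplitz} if for every $\gamma\in\Gamma$ there is a normal subgroup $H$ of finite index such that $\omega$ is constant on $\gamma H$.

Which groups admit strongly aperiodic SFTs, and which dynamical properties these can have, is a standing question of symbolic dynamics on groups, see \cite[Sec.~1]{SSU21} and the overview in \cite{Bit24}. We answer it for minimality and unique ergodicity in the two classes of groups named above.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
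\subsection{The Heisenberg group}
\label{Subsec:Heisenberg}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

On this group, \c{S}ahin, Schraudner and Ugarcovici \cite{SSU21} constructed a strongly aperiodic SFT with an at most two-to-one map onto a minimal strongly aperiodic subshift. Their minimal system is thus a factor of an SFT. The substitutions of \cite{BHP21} yield strictly ergodic, strongly aperiodic subshifts, but these are not defined by local rules.

We work in the subgroup $\Gamma$ of finite index formed by the matrices
\[
[a,b,c]:=\begin{pmatrix}1&9a&9c\\0&1&9b\\0&0&1\end{pmatrix}=x_2^{\,b}\,x_1^{\,a}\,x_3^{\,c},\qquad a,b,c\in\Z,
\]
where $x_1=[1,0,0]$, $x_2=[0,1,0]$ and $x_3=[0,0,1]$. Allowing $3$-adic integers $a,b,c$ gives a compact group $G$ in which $\Gamma$ is dense. For $\zeta=[a,b,c]\neq 1$, divide $(a,b,c)$ by the largest possible power $3^n$ and reduce modulo $9$. We call $n$ the level of $\zeta$, and the resulting vector $\mu(\zeta)\in(\Z/9\Z)^3$ its leading digits. Each $\xi\in G\setminus\Gamma$ defines a Toeplitz configuration $\gamma\mapsto\mu(\xi^{-1}\gamma)$ with center $\xi$.

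Let us read the leading digits along the line $x_2^9x_1^t=[t,9,0]$, writing vectors without commas:
\[
\begin{array}{c|cccccccccc}
t&0&1&2&3&4&5&6&7&8&9\\ \hline
\text{level}&2&0&0&1&0&0&1&0&0&2\\
\mu&\mathbf{010}&100&200&\mathbf{130}&400&500&\mathbf{230}&700&800&\mathbf{110}
\end{array}
\]
If the multiples of $(1,0,0)$ are skipped, the bold entries remain. They are the leading digits of $(k,3,0)$ for $k=0,1,2,3$, so a counter modulo $27$ can check them. The same counter works on the line $[t,3^n,0]$ for every $n\geq1$. Moreover, it couples two consecutive levels. Once the entries of level $n-1$ are correct, the counter forces an entry at each site of level $n$ on the line and prescribes its first digit. Counters in the three directions then align the second digits. In this way finitely many rules force all levels.

Some freedom remains if the center lies in the $3$-adic closure of a line. If the center is not in $\Gamma$, then the counter on this line never moves and its value is arbitrary. We call this a \emph{line defect}. If the center is in $\Gamma$, then the digits at that site are arbitrary, which is a \emph{point defect}. Minimality holds because each defect allowed by the rules is a limit of configurations without defects.

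%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The special linear group}
\label{Subsec:SL}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Since $\SL_N(\Z)$ is not amenable, a subshift on it need not carry any invariant measure. Barbieri, Sablik and Salo \cite{BSS21} obtained strongly aperiodic SFTs for $N\geq5$. Their construction rests on paradoxical decompositions and provides neither minimality nor an invariant measure.

The argument sketched above uses no relation of the Heisenberg group. Its main input is that the $3^n$-th powers of the generators generate the whole subgroup of elements of level at least $n$. For $\SL_N(\Z)$, consider the $N^2-1$ nilpotent matrices
\[
E_{ij}\quad(i\neq j),\qquad E_{ii}+E_{i,i+1}-E_{i+1,i}-E_{i+1,i+1}\quad(1\le i<N),
\]
where $E_{ij}$ are the matrix units. For $N\geq3$, suitable powers of their exponentials generate a subgroup of finite index with the analogous property for a suitable prime. This follows from the congruence subgroup property, see Proposition~\ref{Prop:Lattices}. Hence $N^2-1$ counters produce a strictly ergodic, strongly aperiodic SFT.

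%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Summary and outlook}
\label{Subsec:Summary}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Theorem~\ref{Thm:Main} provides a strictly ergodic, strongly aperiodic SFT on every virtually polycyclic group that is not virtually cyclic, and on every irreducible non-uniform lattice in a linear semisimple group of higher rank. Strong aperiodicity alone was known for polycyclic groups \cite{Jea15}, see also \cite{BS19}. Our contribution is minimality and unique ergodicity. Outside the abelian setting, minimal strongly aperiodic SFTs were known on solvable Baumslag--Solitar groups \cite{AS24} and on unimodular generalized Baumslag--Solitar groups \cite{ABH24}. To our knowledge, none was known on the Heisenberg group or on $\SL_N(\Z)$.

Forcing a hierarchy level by level is the method of \cite{Ber66,Rob71}. The idea of enforcing $p$-adic digits by conditions along lines appears, for $\Z^2$, in the work of Aanderaa and Lewis \cite{AL74} and in the $p$-adic Sudoku of Greenfeld and Tao \cite{GT24}. Toeplitz configurations of a similar kind are used in \cite{BS19}. The passage from an almost one-to-one extension of a profinite action to strict ergodicity is standard, see \cite{CoP08}, and so is the filtration by congruence subgroups, see \cite{DDMS99}. The new ingredients are the counters coupling two levels, which need no commuting generators, and the analysis of their defects.

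The results are stated in Section~\ref{Sec:Results}, where we also introduce the generating sets for which the construction works. We call them frames. Section~\ref{Sec:Rules} defines the rules and shows that every solution has a center. Section~\ref{Sec:Defects} classifies the defects and proves minimality. Frames for the two classes of groups are constructed in Section~\ref{Sec:TwoClasses}. For lattices we rely on unipotent elements, and we do not know whether Theorem~\ref{Thm:Main} extends to uniform lattices of higher rank.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}
\label{Sec:Results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{theorem}
\label{Thm:Main}
Let $\Lambda$ be a group with a subgroup of finite index that is isomorphic to
\begin{enumerate}[(a)]
\item a polycyclic group that is not virtually cyclic, or
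\item an irreducible non-uniform lattice in a connected linear semisimple real Lie group without compact factors and of real rank at least two.
\end{enumerate}
Then $\Lambda$ admits a strictly ergodic, strongly aperiodic SFT. This SFT is the orbit closure of a Toeplitz configuration.
\end{theorem}

For virtually polycyclic groups, and in particular for finitely generated nilpotent groups, this is a complete classification.

\begin{corollary}
\label{Cor:Polycyclic}
For an infinite virtually polycyclic group $\Lambda$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\Lambda$ admits a strictly ergodic, strongly aperiodic SFT.
\item $\Lambda$ admits a strongly aperiodic SFT.
\item $\Lambda$ is not virtually cyclic.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (i) implies (ii). An infinite virtually cyclic group has two ends, and a group with at least two ends has no strongly aperiodic SFT \cite{Coh17}. So (ii) implies (iii). Theorem~\ref{Thm:Main} gives the remaining implication.
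\end{proof}

\begin{remark}
\label{Rem:Isolated}
A minimal SFT is the only subshift obeying its rules. Hence the subshifts of Theorem~\ref{Thm:Main} are isolated in the Hausdorff topology on subshifts. In particular, they are not limits of periodic orbits, although they are Toeplitz. For substitution subshifts on $\Z^2$, the failure of periodic approximation and its spectral meaning are discussed in \cite{BBPT24}.
\end{remark}

We deduce Theorem~\ref{Thm:Main} from a statement about groups of $p$-adic matrices. Let $p$ be an odd prime and let $N\geq1$ and $s\geq2$ be integers. Write $M$ for the ring of $N\times N$ matrices over the $p$-adic integers $\Z_p$, and set
\[
K_n:=1+p^{s+n}M,\qquad n\in\N_0 .
\]
These are compact open normal subgroups of $\GL_N(\Z_p)$. For $x\in K_0$ we have $x^{p^n}\in K_n$, so $x^t$ is defined by continuity for all $t\in\Z_p$.

\begin{definition}[Frame]
\label{Def:Frame}
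Let $\Gamma$ be a subgroup of $K_0$ and put $\Gamma_n:=\Gamma\cap K_n$. Elements $x_j=1+p^sB_j\in\Gamma$, $1\leq j\leq r$, with $r\geq2$ form a \emph{frame} of $\Gamma$ if the following hold.
\begin{enumerate}
\item[(F1)] The matrices $B_1,\dots,B_r$ are linearly independent modulo $p$.
\item[(F2)] For every $n\in\N_0$, the group $\Gamma_n$ is generated by $x_1^{p^n},\dots,x_r^{p^n}$.
\item[(F3)] If $i\neq j$ and $\alpha,\beta\in\Z_p$ satisfy $x_i^\alpha x_j^\beta\in\Gamma$, then $\alpha,\beta\in\Z$.
\end{enumerate}
A group \emph{admits a frame} if it is isomorphic to such a group $\Gamma$ for some $p$, $N$ and $s$.
\end{definition}

In (F2), generation is meant in the algebraic sense, without taking closures. The three matrices of Section~\ref{Subsec:Heisenberg} form a frame with $p=3$ and $s=2$, as one reads off from the matrix entries.

\begin{theorem}[Local rules from a frame]
\label{Thm:Frame}
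Let $\Gamma\leq K_0$ have a frame, and let $\Gamma$ act on its closure $G$ by left translation. Then there are an SFT $\Omega$ on $\Gamma$ and a continuous equivariant surjection $\pi:\Omega\to G$ with the following properties.
\begin{enumerate}[(a)]
\item For Haar almost every $\xi\in G$, the fiber $\pi^{-1}(\xi)$ consists of one Toeplitz configuration.
\item The subshift $\Omega$ is strictly ergodic and strongly aperiodic.
\end{enumerate}
\end{theorem}

Theorem~\ref{Thm:Frame} is proved in Sections~\ref{Sec:Rules} and~\ref{Sec:Defects}. To pass to finite extensions we use the induced action, compare \cite{CaP15}.

\begin{lemma}
\label{Lem:FiniteIndex}
Let $\Gamma$ be a finitely generated subgroup of finite index in $\Lambda$. If $\Gamma$ admits a strictly ergodic, strongly aperiodic SFT containing a Toeplitz configuration, then so does $\Lambda$.
\end{lemma}

\begin{proof}
Let $\Omega\subseteq\Aa^\Gamma$ be such an SFT. Label each $\lambda\in\Lambda$ by a coset $c(\lambda)\in\Gamma\backslash\Lambda$, and require $c(\lambda y)=c(\lambda)y$ for all $y$ in a finite generating set of $\Lambda$. Then $c(\lambda)=\Gamma g^{-1}\lambda$ for a unique coset $g\Gamma$, which is the set of sites with label $\Gamma$. Place letters of $\Aa$ at these sites and a blank elsewhere, and impose the rules of $\Omega$ at every site with label $\Gamma$.

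The resulting SFT on $\Lambda$ is the disjoint union of the clopen sets $g\Omega$, $g\Gamma\in\Lambda/\Gamma$, where $\Omega$ is identified with the set of configurations whose letters sit on $\Gamma$. The group $\Lambda$ permutes these finitely many sets transitively, and the stabilizer $\Gamma$ of $\Omega$ acts on $\Omega$ as before. So freeness, minimality and unique ergodicity are inherited. A Toeplitz configuration stays Toeplitz, since every subgroup of finite index in $\Gamma$ contains a normal subgroup of finite index in $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
By Proposition~\ref{Prop:Polycyclic} in case (a), and by Proposition~\ref{Prop:Lattices} in case (b), a subgroup of finite index in $\Lambda$ admits a frame. Now apply Theorem~\ref{Thm:Frame} and Lemma~\ref{Lem:FiniteIndex}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
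\section{Local rules for leading digits}
\label{Sec:Rules}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next, $\Gamma$ and $x_1,\dots,x_r$ are as in Definition~\ref{Def:Frame}. The present section uses only (F1) and (F2). Let $G$ be the closure of $\Gamma$ and put
\[
G_n:=G\cap K_n,\qquad Z_j:=\{x_j^t\mid t\in\Z_p\},\qquad E:=(\Z/p^2\Z)^r .
\]
The subgroup $G_n$ is open and normal in $G$, and $\Gamma_n$ is dense in it. The standard basis vectors are denoted by $e_1,\dots,e_r$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Leading digits along a line}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lemma}
\label{Lem:Theta}
There are continuous homomorphisms $\theta_n:G_n\to E$, $n\in\N_0$, such that
\begin{enumerate}[(a)]
\item $\theta_n(x_j^{p^nt})=te_j$ for all $t\in\Z_p$ and all $j$;
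\item $\theta_n^{-1}(pE)=G_{n+1}$ and $\ker\theta_n=G_{n+2}$;
\item $\theta_n=p\,\theta_{n+1}$ on $G_{n+1}$.
\end{enumerate}
In particular, $\theta_n(\Gamma_n)=E$, $\theta_n(\Gamma_{n+1})=pE$ and $[G:G_n]=p^{rn}$.
\end{lemma}

\begin{proof}
Put $k=s+n$. Since $k\geq2$ and $p$ is odd, all $B,B'\in M$ satisfy
\begin{align*}
(1+p^kB)(1+p^kB')&\equiv 1+p^k(B+B') \pmod{p^{k+2}},\\
(1+p^kB)^p&\equiv 1+p^{k+1}B \pmod{p^{k+3}}.
\end{align*}
By the first congruence, $1+p^kB\mapsto B \bmod p^2$ is a continuous homomorphism on $K_n$. By the second one and induction, it sends $x_j^{p^n}$ to $B_j$. By (F2), the image of $G_n$ is the span of $B_1,\dots,B_r$ modulo $p^2$. By (F1), this span is a free $\Z/p^2\Z$-module with basis $B_1,\dots,B_r$, and an element of it vanishes modulo $p$ exactly if all its coordinates do. Identifying $B_j$ with $e_j$ gives $\theta_n$, and (a)--(c) follow.
\end{proof}

The \emph{level} of $\zeta\in G\setminus\{1\}$ is the largest $n$ with $\zeta\in G_n$. For this $n$, the \emph{leading digits} of $\zeta$ are
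\[
\mu(\zeta):=\theta_n(\zeta)\in E\setminus pE .
\]
Lemma~\ref{Lem:Theta}~(b) shows that
\begin{equation}
\label{Eq:Stable}
\zeta \text{ has level at most } n,\ \ g\in G_{n+2}
\quad\Longrightarrow\quad
g\zeta \text{ has the same level and } \mu(g\zeta)=\mu(\zeta).
\end{equation}
Thus $\mu$ is locally constant on $G\setminus\{1\}$.

For each direction $j$ we distinguish three kinds of vectors $u\in E$, according to the coordinates $u_i$ with $i\neq j$. We call $u$
\begin{itemize}
\item \emph{$j$-transversal} if one of these coordinates is a unit,
\item \emph{$j$-parallel} if all of them vanish,
\item \emph{$j$-oblique} otherwise.
\end{itemize}
Adding a multiple of $e_j$ does not change the kind. A vector outside $pE$ is $j$-transversal for all $j$ with at most one exception. If $\zeta\in Z_j\setminus\{1\}$, then $\mu(\zeta)$ is $j$-parallel.

\begin{lemma}[Digits along a line]
\label{Lem:Line}
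Let $1\leq j\leq r$.
\begin{enumerate}[(a)]
\item Every $\zeta\in G\setminus Z_j$ has the form $\eta x_j^t$ with $t\in\Z_p$ and $j$-transversal $\mu(\eta)$.
\item Let $\eta$ have level $n$ and let $\mu(\eta)$ be $j$-transversal. Then $\eta\notin Z_j$, and for $t\in\Z_p$,
\[
\mu(\eta x_j^t)=
\begin{cases}
\mu(\eta)+p^{-n}t\,e_j, & t\in p^n\Z_p,\\
p^{n-k}\mu(\eta)+p^{-k}t\,e_j, & t\text{ has valuation } k<n.
\end{cases}
\]
In the first case, $\eta x_j^t$ has level $n$ and its leading digits are $j$-transversal. In the second case it has level $k$, and its leading digits are $j$-oblique if $k=n-1$ and $j$-parallel if $k\leq n-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The compact set $\zeta Z_j$ does not contain $1$, so it contains an element $\eta$ of maximal level $n$. If $\mu(\eta)$ were not $j$-transversal, then $\theta_n(\eta x_j^{cp^n})\in pE$ for some $c\in\Z$. This contradicts maximality.

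(b) Apply $\theta_n$ in the first case and $\theta_k$ in the second, using $\theta_k(\eta)=p^{n-k}\mu(\eta)$. The resulting vectors lie outside $pE$, which determines the level.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The rules and the center of a configuration}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The counters take values in $E':=(\Z/p^3\Z)^r$. Multiplication by $p$ defines an isomorphism $\iota:E\to pE'$. The set of states in direction $j$ is
\[
Q_j:=\{\iota(v)+ke_j\mid v\in E\text{ is $j$-transversal},\ k\in\Z\}\subseteq E'.
\]
A state $w\in Q_j$ displays the digits
\[
\rho(w):=
\begin{cases}
\iota^{-1}(w), & w\in pE',\\
w \bmod p^2, & w\notin pE'.
\end{cases}
\]
The vector $\rho(w)\in E$ is $j$-transversal in the first case and $j$-oblique in the second. It is never $j$-parallel. Our alphabet is
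\[
\Aa:=E\times(E\setminus pE)\times\prod_{j=1}^r\bigl(Q_j\cup\{*\}\bigr),
\]
and the components of a configuration are written as $\omega=(b,u,q_1,\dots,q_r)$.

\begin{definition}[The subshift]
\label{Def:Rules}
Let $\Omega$ be the set of all $\omega\in\Aa^\Gamma$ that satisfy the following for all $\gamma\in\Gamma$ and $1\leq j\leq r$.
\begin{enumerate}
\item[(R1)] $b(\gamma x_j)=b(\gamma)+e_j$.
\item[(R2)] If $b(\gamma)\notin pE$, then $u(\gamma)=b(\gamma)$.
\item[(R3)] $q_j(\gamma)=*$ if and only if $b(\gamma)$ is $j$-transversal.
\item[(R4)] Suppose $q_j(\gamma)\neq*$. If $u(\gamma)$ is $j$-parallel, then $q_j(\gamma)=q_j(\gamma x_j^{-1})$. Otherwise,
\[
q_j(\gamma)=q_j(\gamma x_j^{-1})+e_j\qquad\text{and}\qquad u(\gamma)=\rho\bigl(q_j(\gamma)\bigr).
\]
\end{enumerate}
\end{definition}

These are finitely many local conditions. By (R1) and (R3), on a line $\{\gamma x_j^t\mid t\in\Z\}$ the entry $q_j$ equals $*$ either everywhere or nowhere. We show in Lemma~\ref{Lem:Regular} that $\Omega$ is not empty.

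\begin{proposition}[Existence of a center]
\label{Prop:Center}
For every $\omega\in\Omega$ there is a unique $\xi=:\pi(\omega)\in G$ such that
\begin{equation}
\label{Eq:Center}
b(\gamma)=\theta_0(\xi^{-1}\gamma)\ \text{ for all }\gamma\in\Gamma,
\qquad
u(\gamma)=\mu(\xi^{-1}\gamma)\ \text{ for all }\gamma\in\Gamma\setminus\{\xi\}.
\end{equation}
The map $\pi:\Omega\to G$ is continuous and equivariant.
\end{proposition}

We call $\pi(\omega)$ the \emph{center} of $\omega$. It is found one level at a time. Say that $\omega$ is \emph{$n$-centered} at $\xi\in\Gamma$ if the first identity in \eqref{Eq:Center} holds, and the second one holds whenever $\xi^{-1}\gamma$ has level at most $n$.

\begin{lemma}
\label{Lem:Step}
Let $n\geq1$. If $\omega\in\Omega$ is $(n-1)$-centered at $\xi\in\Gamma$, then it is $n$-centered at some element of $\xi\Gamma_{n+1}$.
\end{lemma}

\begin{proof}
After a translation we may assume $\xi=1$. Then $b=\theta_0$ on $\Gamma$, and $u=\mu$ on $\Gamma\setminus\Gamma_n$. Define
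\[
\delta(\gamma):=u(\gamma)-\theta_n(\gamma),\qquad \gamma\in\Gamma_n\setminus\Gamma_{n+1}.
\]

\underline{Step 1:} If $\gamma\in\Gamma_n$ and $\theta_n(\gamma)$ is $j$-transversal, then $\delta(\gamma)\in pE$ and $\delta(\gamma x_j^{p^n})=\delta(\gamma)$.

Since $n\geq1$, we have $b(\gamma)\in pE$. So $q_j\neq*$ on the line through $\gamma$ in direction $j$. Put
\[
\gamma_k:=\gamma x_j^{kp^{n-1}},\qquad w_k:=q_j(\gamma_k),\qquad k\in\Z .
\]
The sites of the line strictly between $\gamma_{k-1}$ and $\gamma_k$ lie outside $\Gamma_n$. By Lemma~\ref{Lem:Line}~(b), $u$ is $j$-parallel there. Hence (R4) gives $q_j(\gamma_kx_j^{-1})=w_{k-1}$.

Let $p\nmid k$. Then $\gamma_k\notin\Gamma_n$, so $u(\gamma_k)=p\theta_n(\gamma)+ke_j$. This vector is $j$-oblique. Therefore (R4) yields
\begin{equation}
\label{Eq:Counter}
w_k=w_{k-1}+e_j
\qquad\text{and}\qquad
w_k\equiv p\theta_n(\gamma)+ke_j \pmod{p^2}.
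\end{equation}
Now let $p\mid k$, so that \eqref{Eq:Counter} holds for $k-1$ and $k+1$. From $w_k=w_{k+1}-e_j$ we obtain the congruence in \eqref{Eq:Counter} for $k$. Comparing it with the congruence for $k-1$ shows $w_k\neq w_{k-1}$. Thus the second alternative of (R4) applies at $\gamma_k$.

We conclude that $w_k=w_0+ke_j$ and $u(\gamma_k)=\rho(w_k)$ for all $k$. Since $w_0\equiv p\theta_n(\gamma)$ modulo $p^2$, we have $w_0\in pE'$ and $u(\gamma)=\iota^{-1}(w_0)\equiv\theta_n(\gamma)$ modulo $p$. Moreover, $u(\gamma_p)=\iota^{-1}(w_0+pe_j)=u(\gamma)+e_j$. As also $\theta_n(\gamma_p)=\theta_n(\gamma)+e_j$, Step~1 is proved.

\medskip

\underline{Step 2:} The function $\delta$ is constant, with value in $pE$.

By Step~1, $\delta(\gamma x_j^{cp^n})=\delta(\gamma)$ for all $c\in\Z$ whenever $\theta_n(\gamma)$ is $j$-transversal. Let $C$ be the set of all $\gamma\in\Gamma_n$ with $\theta_n(\gamma)\equiv(1,\dots,1)$ modulo $p$. It is a single coset of $\Gamma_{n+1}$. Since $r\geq2$, the values of $\theta_n$ on $C$ are $j$-transversal for every $j$. So $\delta|_C$ is invariant under right multiplication by all $x_j^{\pm p^{n+1}}$. These elements generate $\Gamma_{n+1}$ by (F2). Hence $\delta$ is constant on $C$, with value in $pE$.

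Let $\gamma\in\Gamma_n\setminus\Gamma_{n+1}$ be arbitrary, and let the $i$-th coordinate of $\theta_n(\gamma)$ be a unit. Multiplying by powers of $x_j^{p^n}$ with $j\neq i$, we make all other coordinates equal to $1$. The vector is then $i$-transversal, and a power of $x_i^{p^n}$ takes us into $C$. None of these moves changes $\delta$.

\medskip

Finally, choose $\eta\in\Gamma_{n+1}$ with $\theta_n(\eta)=-\delta$. Then $u(\gamma)=\theta_n(\eta^{-1}\gamma)=\mu(\eta^{-1}\gamma)$ for $\gamma\in\Gamma_n\setminus\Gamma_{n+1}$. For $\gamma\notin\Gamma_n$ we have $u(\gamma)=\mu(\gamma)=\mu(\eta^{-1}\gamma)$ by \eqref{Eq:Stable}. Since $\eta\in\Gamma_2$, also $\theta_0(\eta)=0$. So $\omega$ is $n$-centered at $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Center}]
The elements $x_j$ generate $\Gamma$, so (R1) shows that $b-\theta_0$ is constant. Together with (R2), this means that $\omega$ is $0$-centered at some $\xi_0\in\Gamma$. Lemma~\ref{Lem:Step} yields $\xi_n\in\xi_{n-1}\Gamma_{n+1}$ such that $\omega$ is $n$-centered at $\xi_n$. This sequence converges to some $\xi\in G$, and $\xi_n^{-1}\xi\in G_{n+2}$ for all $n$. Now \eqref{Eq:Center} follows from \eqref{Eq:Stable}.

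Suppose that $\xi'\neq\xi$ also satisfies \eqref{Eq:Center}, and put $g=\xi^{-1}\xi'$. The first identity gives $g\in G_2$. Let $n+1$ be the level of $g$. By density, there is a $\gamma\in\Gamma$ such that $\xi'^{-1}\gamma$ has level $n$. Then $\mu(\xi^{-1}\gamma)-\mu(\xi'^{-1}\gamma)=\theta_n(g)\neq0$, a contradiction.

Equivariance follows from uniqueness. Since $\mu$ is locally constant on $G\setminus\{1\}$, the pairs $(\omega,\xi)$ satisfying \eqref{Eq:Center} form a closed subset of $\Omega\times G$. As $G$ is compact, $\pi$ is continuous.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Line defects and point defects}
\label{Sec:Defects}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now describe the fibers of $\pi$, starting with a formula for the counters. For $y\in\Q_p$, let $\lfloor y\rfloor\in\Z_p$ be obtained by deleting the negative powers of $p$ from the expansion of $y$. Given $\zeta\in G\setminus Z_j$, write $\zeta=\eta x_j^t$ as in Lemma~\ref{Lem:Line}~(a), let $n$ be the level of $\eta$, and set
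\begin{equation}
\label{Eq:Kappa}
\kappa_j(\zeta):=
\begin{cases}
*, & n=0,\\
\iota(\mu(\eta))+\lfloor t/p^{n-1}\rfloor\, e_j, & n\geq1.
\end{cases}
\end{equation}
By Lemma~\ref{Lem:Line}~(b), every other choice of $(\eta,t)$ has the form $(\eta x_j^{cp^n},t-cp^n)$ with $c\in\Z_p$, and it gives the same value. By \eqref{Eq:Stable}, $\kappa_j$ is constant on $G_{n+2}\zeta$. So it is locally constant on $G\setminus Z_j$. With $Z:=Z_1\cup\dots\cup Z_r$, we obtain a locally constant map
\[
\Phi:=(\theta_0,\mu,\kappa_1,\dots,\kappa_r):G\setminus Z\to\Aa .
\]
We call $\xi\in G$ \emph{regular} if $\xi\notin\Gamma Z$, or equivalently if $\xi^{-1}\gamma\notin Z$ for all $\gamma\in\Gamma$. For regular $\xi$, define
\[
\omega_\xi(\gamma):=\Phi(\xi^{-1}\gamma),\qquad\gamma\in\Gamma .
\]
This configuration is Toeplitz because $\Phi$ is locally constant. The group $Z_j$ meets only $p^n$ of the $p^{rn}$ cosets of $G_n$. As $r\geq2$, it has Haar measure zero. Hence the regular points form an invariant set of full measure. In particular, they are dense.

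\begin{lemma}
\label{Lem:Regular}
\begin{enumerate}[(a)]
\item If $\omega\in\Omega$ has center $\xi$ and $\xi^{-1}\gamma\notin Z_j$, then $q_j(\gamma)=\kappa_j(\xi^{-1}\gamma)$.
\item If $\xi$ is regular, then $\omega_\xi\in\Omega$ and $\pi^{-1}(\xi)=\{\omega_\xi\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that the functions $\theta_0,\mu,\kappa_j$ obey (R3) and (R4) at every $\zeta=\eta x_j^t\notin Z_j$. The vector $\theta_0(\zeta)=\theta_0(\eta)+te_j$ is $j$-transversal exactly if $\eta$ has level $n=0$. This is (R3). Let $n\geq1$. If $t\notin p^{n-1}\Z_p$, then $\mu(\zeta)$ is $j$-parallel and $\lfloor t/p^{n-1}\rfloor=\lfloor (t-1)/p^{n-1}\rfloor$. If $t\in p^{n-1}\Z_p$, then $\lfloor t/p^{n-1}\rfloor=\lfloor (t-1)/p^{n-1}\rfloor+1$, and Lemma~\ref{Lem:Line}~(b) shows $\mu(\zeta)=\rho(\kappa_j(\zeta))$. This is (R4).

(a) The line through $\gamma$ in direction $j$ does not contain $\xi$. By \eqref{Eq:Center}, both $q_j$ and $\kappa_j(\xi^{-1}\,\cdot\,)$ obey (R3) and (R4) on it, with the same entries $b$ and $u$. If one of them is $*$, so is the other. Otherwise, Lemma~\ref{Lem:Line}~(b) provides a site on the line where $u$ is $j$-transversal. At this site, (R4) forces the state $\iota(u)$. Given $u$, the state at one site determines the states at both neighbors. So the two functions agree on the line.

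(b) Rules (R1) and (R2) are immediate for $\omega_\xi$, and (R3) and (R4) were just checked. Thus $\omega_\xi\in\Omega$, and its center is $\xi$. By \eqref{Eq:Center} and (a), no other configuration has this center.
\end{proof}

The remaining fibers contain the defects. The next statement says that the rules allow no more of them than compactness requires.

\begin{proposition}[All defects are limits]
\label{Prop:Limits}
The set $\{\omega_\xi\mid \xi\text{ regular}\}$ is dense in $\Omega$.
\end{proposition}

For the proof, we first show that a defect is determined by a single letter. This is the only place where (F3) is needed.

\begin{lemma}[Classification of defects]
\label{Lem:Defects}
Let $\omega\in\Omega$ have center $\xi$.
\begin{enumerate}[(a)]
\item (Line defect.) If $\xi\in Z_j\setminus\Gamma$, then $q_j$ is constant on the line $\{x_j^k\mid k\in\Z\}$, with value in $Q_j$. All other entries of $\omega$ are determined by $\xi$.
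\item (Point defect.) If $\xi=1$, then $\omega$ is determined by the letter $\omega(1)$.
\end{enumerate}
In both cases, $\omega$ is the only element of $\Omega$ with center $\xi$ and with the letter $\omega(1)$ at $1$.
\end{lemma}

\begin{proof}
By \eqref{Eq:Center} and Lemma~\ref{Lem:Regular}~(a), the center determines all entries except $u(\xi)$, if $\xi\in\Gamma$, and the entries $q_i(\gamma)$ with $\xi^{-1}\gamma\in Z_i$. The latter differ from $*$ by (R3). Condition (F3) with one exponent equal to zero gives $\Gamma\cap Z_i=\{x_i^k\mid k\in\Z\}$.

(a) Write $\xi=x_j^\alpha$ with $\alpha\in\Z_p\setminus\Z$. If $\xi^{-1}\gamma=x_i^\beta$, then $\gamma=x_j^\alpha x_i^\beta$. By (F3), this is impossible for $i\neq j$. For $i=j$, it means that $\gamma=x_j^k$ with $k\in\Z$. At these sites $u=\mu(x_j^{k-\alpha})$ is $j$-parallel, so $q_j$ is constant by (R4).

(b) The entries in question are $u(1)$ and $q_i(x_i^k)$. Since $u(x_i^k)$ is $i$-parallel for $k\neq0$, the state $q_i(x_i^k)$ is constant for $k\geq0$ and for $k\leq-1$. By (R4), the state $q_i(x_i^{-1})$ is determined by $u(1)$ and $q_i(1)$.
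\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Limits}]
Let $\omega\in\Omega$ have a center $\xi$ that is not regular. After a translation, we are in one of the two cases of Lemma~\ref{Lem:Defects}. It suffices to find, for all large $n$, elements
\begin{equation}
\label{Eq:Goal}
\zeta_n\in G\setminus Z\qquad\text{with}\qquad \Phi(\zeta_n)=\omega(1)\quad\text{and}\quad\zeta_n\to\xi^{-1}.
\end{equation}
Indeed, $\Phi$ is locally constant and the regular points are dense. So there are then regular $\xi_n\to\xi$ with $\omega_{\xi_n}(1)=\omega(1)$. Every limit point of $(\omega_{\xi_n})_n$ has center $\xi$ and the letter $\omega(1)$ at $1$. By Lemma~\ref{Lem:Defects}, it equals $\omega$.

We use the following observation. Let $w=\iota(v)+ce_j\in Q_j$ with $v$ $j$-transversal and $c\in\Z$. For $n\geq1$, choose $\eta_n\in G_n$ with $\theta_n(\eta_n)=v$. Then \eqref{Eq:Kappa} gives
\begin{equation}
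\label{Eq:Realize}
\kappa_j\bigl(\eta_nx_j^{cp^{n-1}+l}\bigr)=w\qquad\text{for all integers } 0\leq l<p^{n-1}.
\end{equation}

\underline{Line defect:} Let $\xi^{-1}=x_j^\alpha$ with $\alpha\notin\Z$. Apply \eqref{Eq:Realize} to $w=q_j(1)$, with $l$ the residue of $\alpha$ modulo $p^{n-1}$. The resulting elements $\zeta_n$ converge to $\xi^{-1}$ and satisfy $\kappa_j(\zeta_n)=q_j(1)$. We have $\xi^{-1}\neq1$, and $\xi^{-1}\notin Z_i$ for $i\neq j$, because $\mu(\xi^{-1})$ is $i$-transversal. So all other components of $\Phi$ are defined and constant near $\xi^{-1}$. They agree there with the components of $\omega(1)$, by \eqref{Eq:Center} and Lemma~\ref{Lem:Regular}~(a). This proves \eqref{Eq:Goal}.

\medskip

\underline{Point defect:} Let $\xi=1$ and write $\omega(1)=(0,a,w_1,\dots,w_r)$ with $w_i\in Q_i$. If $a$ is $i$-transversal, then (R4) forces $w_i=\iota(a)$. For such $i$, every $\zeta$ of level at least $2$ with $\mu(\zeta)=a$ lies outside $Z_i$ and satisfies $\kappa_i(\zeta)=\iota(a)$. It also satisfies $\theta_0(\zeta)=0$.

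Hence, if $a$ is $i$-transversal for all $i$, any $\zeta_n\in G_n$ with $\theta_n(\zeta_n)=a$ will do. Otherwise there is exactly one exceptional direction $j$. It remains to find $\zeta_n\to1$ outside $Z_j$ with $\mu(\zeta_n)=a$ and $\kappa_j(\zeta_n)=w_j$. We apply \eqref{Eq:Realize} to $w=w_j=\iota(v)+ce_j$.
\begin{itemize}
\item If $a$ is $j$-oblique, then $a=\rho(w_j)$ by (R4). So $p\nmid c$ and $a=pv+ce_j$. Take $l=0$. Lemma~\ref{Lem:Line}~(b) gives $\mu(\zeta_n)=pv+ce_j=a$.
\item If $a$ is $j$-parallel, write $a=de_j$ with $0<d<p^2$ and $p\nmid d$. Take $l=dp^{n-3}$ for $n\geq3$. The exponent $cp^{n-1}+l$ has valuation $n-3$, and Lemma~\ref{Lem:Line}~(b) gives $\mu(\zeta_n)=(d+cp^2)e_j=a$.
\end{itemize}
In both cases $\zeta_n\to1$, and \eqref{Eq:Goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Frame}]
By Lemma~\ref{Lem:Regular}~(b), the set $\Omega$ of Definition~\ref{Def:Rules} is not empty, so it is an SFT. The same lemma proves (a). Since $\Gamma$ acts freely on $G$ and $\pi$ is equivariant, $\Omega$ is strongly aperiodic.

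Let $\Omega'\subseteq\Omega$ be a subshift. Then $\pi(\Omega')$ is non-empty, closed and invariant under the dense subgroup $\Gamma$. Hence $\pi(\Omega')=G$, and in particular $\pi$ is onto. By Lemma~\ref{Lem:Regular}~(b), $\Omega'$ contains $\omega_\xi$ for every regular $\xi$. Proposition~\ref{Prop:Limits} gives $\Omega'=\Omega$. Thus $\Omega$ is minimal.

The map $\xi\mapsto\omega_\xi$ is Borel and equivariant on the set of regular points. So the image $\nu$ of the Haar measure under this map is an invariant probability measure on $\Omega$. Let $\nu'$ be another one. Then $\pi_*\nu'$ is invariant under $\Gamma$, hence under $G$, so it is the Haar measure. Therefore $\omega=\omega_{\pi(\omega)}$ for $\nu'$-almost every $\omega$, and $\nu'=\nu$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two classes of groups}
\label{Sec:TwoClasses}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

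It remains to construct frames. In both classes, (F2) is proved by comparing the index of $\Gamma_n$ with the index of the subgroup generated by the $p^n$-th powers of the generators.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Polycyclic groups}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use three classical facts, see \cite[Ch.~2, 5 and 6]{Seg83}. Every polycyclic group embeds in some $\GL_k(\Z)$ (Auslander--Swan). Every solvable subgroup of $\GL_k(\C)$ has a triangularizable subgroup of finite index (Lie--Kolchin--Mal'cev). The logarithms of the elements of a unipotent subgroup of $\GL_k(\Z)$ span a rational vector space whose dimension is the Hirsch length of the subgroup (Mal'cev).

\begin{proposition}
\label{Prop:Polycyclic}
Every polycyclic group $\Lambda$ that is not virtually cyclic has a subgroup of finite index that admits a frame.
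\end{proposition}

\begin{proof}
The Hirsch length $r$ of $\Lambda$ is at least $2$. Fix an odd prime $p$.

\underline{Step 1:} We choose a representation. Passing to a subgroup of finite index, assume that $\Lambda\leq\GL_k(\Z)$ is triangularizable over $\C$. Its unipotent elements form a normal subgroup $U$ with abelian quotient. Passing to finite index again, assume $\Lambda/U\cong\Z^d$, and let $\chi_1,\dots,\chi_d:\Lambda\to\Z$ be the coordinates. Enlarge the representation by the $d$ diagonal blocks $\left(\begin{smallmatrix}1&\chi_i\\0&1\end{smallmatrix}\right)$. Now $\Lambda\leq\GL_N(\Z)$ with $N=k+2d$.

Take $r-d$ elements of $U$ with linearly independent logarithms, and $d$ elements that map to the standard basis of $\Z^d$. Replace them by positive powers $g_1,\dots,g_r$ that are congruent to $1$ modulo $p$. Their $p$-adic logarithms $Y_1,\dots,Y_r\in pM$ are linearly independent over $\Q_p$. Indeed, the first $r-d$ are independent rational matrices that vanish in the new blocks, and the last $d$ are independent in the new blocks.

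\medskip

\underline{Step 2:} We bound the index of congruence subgroups from below. Let $W$ be the $\Q_p$-span of the $Y_i$, and choose $c\in\N$ with $p^c(W\cap M)\subseteq\sum_i\Z_pY_i$. Let $m>2c$ and $B\in W\cap M$. Then $p^mB=\sum_it_iY_i$ with $t_i\in p^{m-c}\Z_p$. Since $2(m-c)\geq m+1$,
\[
g_1^{t_1}\cdots g_r^{t_r}=\exp(t_1Y_1)\cdots\exp(t_rY_r)\equiv1+p^mB\pmod{p^{m+1}}.
\]
The congruence persists if the $t_i$ are replaced by sufficiently close integers. The module $W\cap M$ is a direct summand of $M$ of rank $r$, so $B$ takes $p^r$ values modulo $p$. Put $s:=2c+1$ and $\Gamma:=\Lambda\cap K_0$. This subgroup has finite index in $\Lambda$, and we have shown
\begin{equation}
\label{Eq:Lower}
[\Gamma:\Gamma_n]\geq p^{rn}\qquad\text{for all } n\in\N_0 .
\end{equation}

\underline{Step 3:} We choose the frame. Since $U$ is torsion-free nilpotent and $\Lambda/U$ is free abelian, there is a series $\Gamma=H_1\rhd H_2\rhd\dots\rhd H_{r+1}=\{1\}$ with infinite cyclic factors. Let $x_j\in H_j$ generate $H_j/H_{j+1}$. Then every element of $\Gamma$ has the form $x_1^{t_1}\cdots x_r^{t_r}$ with $t\in\Z^r$.

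The subgroup generated by the $x_j^{p^n}$ meets each factor of the series in a subgroup of index at most $p^n$. So it has index at most $p^{rn}$ in $\Gamma$. It is contained in $\Gamma_n$, and by \eqref{Eq:Lower} it equals $\Gamma_n$. This is (F2). The group $\Gamma/\Gamma_1$ has order $p^r$ and is isomorphic to the span of $B_1,\dots,B_r$ modulo $p$. This gives (F1), so Lemma~\ref{Lem:Theta} applies.

For (F3), we show that $t\mapsto x_1^{t_1}\cdots x_r^{t_r}$ is injective on $\Z_p^r$. Suppose that $t\neq t'$ have the same image, and let $n$ be the smallest valuation of a coordinate of $t-t'$. The elements $x_j^{t_j-t_j'}$ lie in $G_n$, and $G_n/G_{n+1}$ is central in $G/G_{n+1}$. Hence their product lies in $G_{n+1}$. Applying $\theta_n$ gives $p^{-n}(t-t')\equiv0$ modulo $p$, a contradiction. Thus only integer vectors are mapped into $\Gamma$. This proves (F3) for $i<j$, and the case $i>j$ follows by taking inverses.
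\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Non-uniform lattices of higher rank}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $\bG\leq\GL_N$ be a connected, simply connected, almost $\Q$-simple algebraic group over $\Q$ that is isotropic over $\Q$ and has real rank at least two. Let $\bU^+$ and $\bU^-$ be the unipotent radicals of two opposite minimal parabolic $\Q$-subgroups. We rely on the following theorems.
\begin{enumerate}
\item[(A)] \emph{Arithmeticity} \cite[Ch.~IX]{Mar91}. Every lattice as in Theorem~\ref{Thm:Main}~(b) has a subgroup of finite index that is isomorphic to a subgroup of finite index in $\bG(\Z)$, for some such $\bG$.
\item[(B)] \emph{Unipotent generation} \cite{Tit76,Rag92,Ven94}. A subgroup of $\bG(\Z)$ that contains subgroups of finite index of both $\bU^+(\Z)$ and $\bU^-(\Z)$ has finite index.
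\item[(C)] \emph{Finiteness of the congruence kernel} \cite{Rag76,Rag86}, see also \cite{PR10}. The natural map from the profinite completion of $\bG(\Z)$ to $\GL_N(\widehat\Z)$ has a kernel of finite order $c_{\bG}$. Consequently, every subgroup $\Delta$ of finite index satisfies
\[
[\bG(\Z):\Delta]\leq c_{\bG}\,\bigl[\,\overline{\bG(\Z)}:\overline{\Delta}\,\bigr],
\]
where the closures are taken in $\GL_N(\widehat\Z)=\prod_\ell\GL_N(\Z_\ell)$ and $\ell$ runs over all primes.
\end{enumerate}

\begin{proposition}
\label{Prop:Lattices}
Every lattice as in Theorem~\ref{Thm:Main}~(b) has a subgroup of finite index that admits a frame.
\end{proposition}

Condition (F3) is supplied by the following lemma.

\begin{lemma}
\label{Lem:Integrality}
Let $X_1,\dots,X_r$ be linearly independent nilpotent matrices such that $X_j^l/l!$ has integer entries for all $j$ and $l$. There is a $D\in\N$ such that the following holds for every positive multiple $m$ of $D$ and every prime $p$. If $i\neq j$ and $\sigma,\tau\in\Q_p$, and if $\exp(\sigma X_i)\exp(\tau X_j)$ lies in the group generated by $\exp(mX_1),\dots,\exp(mX_r)$, then $\sigma,\tau\in m\Z$.
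\end{lemma}

\begin{proof}
Fix $i\neq j$ and put $\varphi(\sigma,\tau):=\exp(\sigma X_i)\exp(\tau X_j)-1$. The additive group $\C^2$ acts on complex matrices by $A\mapsto\exp(\sigma X_i)A\exp(\tau X_j)$. The stabilizer of the identity is trivial, because $X_i$ and $X_j$ are independent and $\exp$ is injective on nilpotent matrices. Orbits of unipotent groups in affine varieties are closed \cite[Prop.~4.10]{Bor91}. Since the characteristic is zero, $\varphi$ is a closed embedding. It is defined over $\Q$. So there are polynomials $f,f'$ in the matrix entries, with rational coefficients, such that $f\circ\varphi=\sigma$ and $f'\circ\varphi=\tau$. They vanish at $0$.

Let $\psi$ be a rational linear form on matrices with $\psi(X_i)=1$ and $\psi(X_l)=0$ for $l\neq i$. Then $\psi\circ\varphi=\sigma+R(\sigma,\tau)$, where the polynomial $R$ has only terms of degree at least two. The polynomial $F:=\psi-R(f,f')$ satisfies $F\circ\varphi=\sigma$, and $F-\psi$ has only terms of degree at least two. Let $D$ be a common denominator of the coefficients of $F$, for all ordered pairs $(i,j)$.

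Let $D\mid m$, and let $g=\exp(\sigma X_i)\exp(\tau X_j)$ lie in the given group. Since $\exp(\pm mX_l)\equiv1\pm mX_l$ modulo $m^2$, we have
\[
g-1=m\sum_lc_lX_l+m^2A
\]
with $c_l\in\Z$ and an integer matrix $A$. Therefore $\sigma=F(g-1)\in mc_i+D^{-1}m^2\Z\subseteq m\Z$. The same argument for $g^{-1}$ and the pair $(j,i)$ gives $\tau\in m\Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Lattices}]
By (A), it suffices to treat a subgroup $\Lambda$ of finite index in $\bG(\Z)$.

\underline{Step 1:} We choose the generators. Let $\fg$ be the Lie algebra of $\bG$ over $\Q$, and let $r=\dim\fg\geq3$. The span of the nilpotent matrices in $\fg$ is non-zero and invariant under the Zariski dense group $\bG(\Q)$. So it is an ideal, and hence equal to $\fg$. Thus $\fg$ has a basis $X_1,\dots,X_r$ of nilpotent matrices that contains bases of the Lie algebras of $\bU^+$ and $\bU^-$. After rescaling, all $X_j^l/l!$ have integer entries and $\exp(X_j)\in\Lambda$.

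Take $D$ from Lemma~\ref{Lem:Integrality}, and an odd prime $p\nmid D$ such that the $X_j$ are linearly independent modulo $p$. For $k\geq2$, put
\[
\Delta_k:=\bigl\langle\exp(Dp^kX_1),\dots,\exp(Dp^kX_r)\bigr\rangle\leq\Lambda,
\qquad
P_k:=\bG(\Q_p)\cap(1+p^kM).
\]
The groups $\Delta_k\cap\bU^\pm(\Z)$ are Zariski dense in $\bU^\pm$, so they have finite index in $\bU^\pm(\Z)$. By (B), $\Delta_k$ has finite index in $\bG(\Z)$.

\medskip

\underline{Step 2:} We bound this index. If $g\in P_k$, then $\log g$ lies in $(\fg\otimes\Q_p)\cap p^kM$. By the choice of $p$, this intersection equals $p^k\sum_j\Z_pX_j$. Moreover, $g\equiv1+\log g$ modulo $p^{k+1}$. Hence $P_k/P_{k+1}$ has order $p^r$, and $\Delta_k$ maps onto it. Since $\Delta_k\supseteq\Delta_l$ for all $l\geq k$, the closure of $\Delta_k$ in $\GL_N(\Z_p)$ is $P_k$.

The closure $\overline{\Delta_k}$ in $\GL_N(\widehat\Z)$ contains $\exp(tDp^kX_j)$ for all $t\in\widehat\Z$, in particular for $t$ supported at a single prime. So it is the product over all primes $\ell$ of the closed subgroups generated by the sets $\exp(Dp^k\Z_\ell X_j)$. For $\ell\neq p$, this factor does not depend on $k$. For $\ell=p$, it is $P_k$. Thus $[\overline{\Delta_2}:\overline{\Delta_k}]=p^{r(k-2)}$. By (C), there is a constant $c$ such that
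\begin{equation}
\label{Eq:Upper}
[\Delta_2:\Delta_k]\leq c\,p^{r(k-2)}\qquad\text{for all }k\geq2 .
\end{equation}

\underline{Step 3:} We verify the three conditions. We have $[\Delta_k:\Delta_{k+1}]=p^rd_k$ with the positive integers
\[
d_k:=[\Delta_k\cap P_{k+1}:\Delta_{k+1}].
\]
By \eqref{Eq:Upper}, the products $d_2\cdots d_k$ are bounded. So there is an $s\geq2$ with $d_k=1$ for all $k\geq s$. Put $\Gamma:=\Delta_s$ and $x_j:=\exp(Dp^sX_j)$. By induction on $n$,
\[
\Gamma_n=\Delta_s\cap P_{s+n}=\Delta_{s+n},
\]
which is (F2). Condition (F1) holds since $B_j\equiv DX_j$ modulo $p$. Finally, $x_j^\alpha=\exp(\alpha Dp^sX_j)$ for $\alpha\in\Z_p$. So (F3) is Lemma~\ref{Lem:Integrality} with $m=Dp^s$.
\end{proof}

\begin{thebibliography}{DDMS99}

\bibitem[AL74]{AL74}
S.~O. Aanderaa and H.~R. Lewis, \emph{Linear sampling and the $\forall\exists\forall$ case of the decision problem}, J. Symbolic Logic \textbf{39} (1974), 519--548.

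\bibitem[ABH24]{ABH24}
N.~Aubrun, N.~Bitar and S.~Huriot-Tattegrain, \emph{Strongly aperiodic SFTs on generalized Baumslag--Solitar groups}, Ergodic Theory Dynam. Systems \textbf{44} (2024), arXiv:2204.11492.

\bibitem[AS24]{AS24}
N.~Aubrun and M.~Schraudner, \emph{Tilings of the hyperbolic plane of substitutive origin as subshifts of finite type on Baumslag--Solitar groups $BS(1,n)$}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024).

\bibitem[BBPT24]{BBPT24}
R.~Band, S.~Beckus, F.~Pogorzelski and L.~Tenenbaum, \emph{Spectral approximation for substitution systems}, arXiv:2408.09282.

\bibitem[BS19]{BS19}
S.~Barbieri and M.~Sablik, \emph{A generalization of the simulation theorem for semidirect products}, Ergodic Theory Dynam. Systems \textbf{39} (2019), 3185--3206.

\bibitem[BSS21]{BSS21}
S.~Barbieri, M.~Sablik and V.~Salo, \emph{Self-simulable groups}, arXiv:2104.05141.

\bibitem[BHP21]{BHP21}
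S.~Beckus, T.~Hartnick and F.~Pogorzelski, \emph{Symbolic substitution systems beyond abelian groups}, arXiv:2109.15210.

\bibitem[Ber66]{Ber66}
R.~Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math. Soc. \textbf{66} (1966).

\bibitem[Bit24]{Bit24}
N.~Bitar, \emph{Realizability of subgroups by subshifts of finite type}, arXiv:2406.04132.

\bibitem[Bor91]{Bor91}
A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[CaP15]{CaP15}
D.~Carroll and A.~Penland, \emph{Periodic points on shifts of finite type and commensurability invariants of groups}, New York J. Math. \textbf{21} (2015), 811--822.

\bibitem[Coh17]{Coh17}
D.~B. Cohen, \emph{The large scale geometry of strongly aperiodic subshifts of finite type}, Adv. Math. \textbf{308} (2017), 599--626.

\bibitem[CoP08]{CoP08}
M.~I. Cortez and S.~Petite, \emph{$G$-odometers and their almost one-to-one extensions}, J. London Math. Soc. (2) \textbf{78} (2008), 1--20.

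\bibitem[DDMS99]{DDMS99}
J.~D. Dixon, M.~P.~F. du~Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem[DR21]{DR21}
B.~Durand and A.~Romashchenko, \emph{The expressiveness of quasiperiodic and minimal shifts of finite type}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 1086--1138.

\bibitem[GT24]{GT24}
R.~Greenfeld and T.~Tao, \emph{A counterexample to the periodic tiling conjecture}, Ann. of Math. (2) \textbf{200} (2024), 301--363.

\bibitem[Jea15]{Jea15}
E.~Jeandel, \emph{Aperiodic subshifts on polycyclic groups}, arXiv:1510.02360.

\bibitem[Lab19]{Lab19}
S.~Labb\'e, \emph{A self-similar aperiodic set of 19 Wang tiles}, Geom. Dedicata \textbf{201} (2019), 81--109.

\bibitem[Mar91]{Mar91}
G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[PR10]{PR10}
G.~Prasad and A.~S. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre}, in: Collected papers of John Milnor, vol.~V, Amer. Math. Soc., 2010.

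\bibitem[Rag76]{Rag76}
M.~S. Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{46} (1976), 107--161.

\bibitem[Rag86]{Rag86}
M.~S. Raghunathan, \emph{On the congruence subgroup problem, II}, Invent. Math. \textbf{85} (1986), 73--117.

\bibitem[Rag92]{Rag92}
M.~S. Raghunathan, \emph{A note on generators for arithmetic subgroups of algebraic groups}, Pacific J. Math. \textbf{152} (1992), 365--373.

\bibitem[Rob71]{Rob71}
R.~M. Robinson, \emph{Undecidability and nonperiodicity for tilings of the plane}, Invent. Math. \textbf{12} (1971), 177--209.

\bibitem[\c{S}SU21]{SSU21}
A.~A. \c{S}ahin, M.~Schraudner and I.~Ugarcovici, \emph{A strongly aperiodic shift of finite type on the discrete Heisenberg group using Robinson tilings}, Illinois J. Math. \textbf{65} (2021), arXiv:2009.07751.

\bibitem[Seg83]{Seg83}
D.~Segal, \emph{Polycyclic groups}, Cambridge University Press, 1983.

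\bibitem[Tit76]{Tit76}
J.~Tits, \emph{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris S\'er. A \textbf{283} (1976), 693--695.

\bibitem[Ven94]{Ven94}
T.~N. Venkataramana, \emph{On systems of generators of arithmetic subgroups of higher rank groups}, Pacific J. Math. \textbf{166} (1994), 193--212.

\end{thebibliography}

\end{document}
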